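\documentclass[11pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cHZ}{c^{\circ}_{HZ}}

\begin{document}

\title{An almost existence theorem for cotangent bundles of surfaces}
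\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a proper Hamiltonian on the cotangent bundle of a closed surface, we prove that almost every non-empty energy level carries a periodic orbit. This follows from an alternative between contractible orbits and positive entropy, which holds in every dimension when the fundamental group has exponential growth. We also prove the Weinstein conjecture for hypersurfaces of restricted contact type in the cotangent bundle of any closed manifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $N$ be a closed connected Riemannian manifold of dimension $n\geq 2$. We equip $T^*N$ with the symplectic form $d\lambda$, where $\lambda=p\,dq$. A smooth function on a symplectic manifold is called exhausting if it is proper and bounded below. Periodic orbits are always non-constant, and they may be multiply covered. We say that \emph{almost existence} holds on an open symplectic manifold if, for every exhausting $H$ and almost every $c>\min H$, the level $H^{-1}(c)$ carries a periodic orbit. The model result is the following.

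\begin{theorem}[Hofer-Zehnder, Struwe \cite{HZ,Str}]\label{t:HZ}
Almost existence holds on $\RR^{2n}$. It also holds on any symplectic manifold whose relatively compact open sets have finite Hofer-Zehnder capacity.
\end{theorem}

A single regular level in $\RR^{2n}$ can be free of periodic orbits, and in some closed symplectic manifolds so can a whole interval of levels; see the survey \cite{Gin}. For cotangent bundles, the study of the next two problems goes back to Hofer and Viterbo \cite{HV}.

\begin{question}\label{q:main}
Does almost existence hold on $T^*N$?
\end{question}

\begin{conjecture}[Weinstein conjecture for cotangent bundles]\label{con:W}
Every closed hypersurface of contact type in $T^*N$ carries a closed characteristic.
\end{conjecture}

A positive answer to the question implies the conjecture. Earlier results are of two kinds.
\begin{enumerate}
\item Some restrict the Hamiltonian. They treat levels that enclose the zero section \cite{HV,BPS,Web}, or Hamiltonians that are fiberwise convex and superlinear \cite{Con}.
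\item Others restrict $N$. Viterbo \cite{Vit97} proved Conjecture \ref{con:W} for simply connected $N$. Disk bundles have finite capacity if $N$ has a circle action with non-contractible orbits \cite{Irie}, if the Hurewicz map $\pi_2(N)\to H_2(N)$ is non-zero \cite{AFO}, or if $N$ is rationally inessential \cite{FP}. Barraud, Damian, Humili\`ere and Oancea \cite{BDHO} obtained further almost existence results for manifolds that are not aspherical.
\end{enumerate}
None of these applies to an arbitrary hypersurface when $N$ is negatively curved. To our knowledge, Question \ref{q:main} was open already for orientable surfaces of genus at least two. In that dimension Conjecture \ref{con:W} follows from a theorem of Taubes \cite{Tau}, but a general energy level is not of contact type.

Recall that a hypersurface has \emph{restricted contact type} if some global primitive of $d\lambda$ restricts to a contact form on it. Our results are collected in the next theorem.

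\begin{theorem}\label{t:main}
Let $N$ be a closed connected manifold of dimension at least two.
\begin{enumerate}[label=(\Alph*)]
\item (Corollary \ref{co:surface}) If $N$ is a surface, then almost existence holds on $T^*N$.
\item (Lemma \ref{l:below}, Corollary \ref{co:entropy}) Suppose that $\pi_1(N)$ has exponential growth. For every exhausting $H$ on $T^*N$ there is $c_H\in[\min H,\infty]$ with the following properties. Almost every level between $\min H$ and $c_H$ carries a contractible periodic orbit, and the flow has positive topological entropy on almost every level above $c_H$.
\item (Theorem \ref{t:restricted}) A closed hypersurface of restricted contact type in $T^*N$ carries either a contractible closed characteristic, or one in every non-trivial free homotopy class of loops in $T^*N$.
\end{enumerate}
\end{theorem}

Part (A) answers Question \ref{q:main} for surfaces, with no assumption on the shape or position of the levels. In part (B) the number $c_H$ plays the role that Ma\~n\'e's critical value has for convex Hamiltonians \cite{Con}. Positive entropy was known for fiberwise star-shaped levels \cite{MS}. Part (C) has the following consequence.

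\begin{corollary}\label{co:W}
Conjecture \ref{con:W} holds for hypersurfaces of restricted contact type. In particular it holds for every contact type hypersurface $\Sigma$ such that $H^1(N;\RR)\to H^1(\Sigma;\RR)$ is onto.
\end{corollary}

\begin{proof}
Use part (C) if $\pi_1(N)\neq 1$, and \cite{Vit97} otherwise. In the second statement, the contact form differs from $\lambda|_\Sigma$ by a closed form, and this extends to a closed form on $T^*N$.
\end{proof}

Parts (A) and (B) rest on one geometric statement. Let $X$ be the universal cover of $N$. We use the same notation for a function $h$ on $T^*N$ and its lift to $T^*X$, and write $\phi^s_h$ for either flow. We denote by $\cHZ$ the version of the Hofer-Zehnder capacity that only takes contractible orbits into account (see Section \ref{ss:HZ}).

\begin{theorem}\label{t:hole}
Let $h\geq0$ be a smooth function on $T^*N$ which equals a constant $m$ on $\{|p|\geq R\}$, and let $0<\rho<m/(2R)$. Suppose that for every $q\in X$ there is $q'\in X$ with
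\[
d(q,q')\leq\rho\qquad\text{and}\qquad \phi^1_h(T_q^*X)\cap T^*_{q'}X=\emptyset .
\]
Then the interior of $h^{-1}(0)$ has finite capacity $\cHZ$.
\end{theorem}

The idea of the proof is due to Mak, Sun and Varolgunes \cite{MSV}. They showed that if the unit in the relative symplectic cohomology of a compact set has one representative of positive valuation, then taking powers forces the unit to vanish. We apply this to a cotangent fiber of $X$. The missed point $q'$ gives a representative of valuation almost $m-2R\rho$, and taking powers leads to the bound on the capacity. So when the capacity is infinite, the flow spreads fibers over whole balls in $X$ at a definite speed. This produces entropy, and on a three-dimensional level Katok's theorem then produces periodic orbits.

We work with microlocal sheaves in place of Floer complexes \cite{Tam,GKS,GS}. In that setting the complex of closed orbits is a trace, obtained by integrating the complexes of the fibers over $N$; compare \cite{Chiu,KSZ}.

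\begin{remark}
Our methods leave several things open. Katok's theorem gives no bound on periods, so we do not show that disk bundles of surfaces have finite Hofer-Zehnder capacity. For $n\geq3$ we do not answer Question \ref{q:main}, and we prove Conjecture \ref{con:W} only in the cases of Corollary \ref{co:W}.
\end{remark}

\section{Preliminary}

Hamilton's equations are $\dot q=\partial_ph$ and $\dot p=-\partial_qh$. The action of an orbit segment $x:[0,s]\to T^*X$ is $\int_0^s(h(x)-\lambda(\dot x))$. We write $|Z|$ for the Lebesgue measure of $Z\subset\RR$.

\subsection{Hofer-Zehnder capacity}\label{ss:HZ}

Let $U\subset T^*N$ be open. A smooth function $g\geq0$ on $T^*N$ is \emph{admissible} for $U$ if
\begin{enumerate}
\item it vanishes on a non-empty open set;
\item it equals its maximum $m(g)$ outside a compact subset of $U$;
\item it has no periodic orbit of period at most $1$ that is contractible in $T^*N$.
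\end{enumerate}
Then $\cHZ(U)$ is the supremum of $m(g)$ over admissible $g$. For an exhausting $H$ we set
\[
c_H:=\sup\{c\mid \cHZ(\{H<c\})<\infty\}.
\]

Given a compact set $Z\subset\RR$ and $\delta>0$, we fix a smooth function $f_\delta:\RR\to\RR$ such that
\begin{equation}\label{eq:f}
f_\delta=0\text{ near }-\infty,\qquad 0\leq f_\delta'\leq1,\qquad f'_\delta|_Z=1,\qquad \operatorname{supp}f'_\delta\subset Z+[-\delta,\delta].
\end{equation}
Note that $\max f_\delta\geq|Z|$. The next lemma is a standard variant of Theorem \ref{t:HZ}.

\begin{lemma}\label{l:below}
For almost every $c\in(\min H,c_H)$ the level $H^{-1}(c)$ carries a contractible periodic orbit.
\end{lemma}

\begin{proof}
The regular values form an open set of full measure. For each $L>0$, those whose level has a contractible orbit of period at most $L$ form a relatively closed subset. So if the lemma fails, there is a compact set $Z\subset(\min H,c_H)$ of regular values with $|Z|>0$ whose levels have no contractible orbits.

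Fix $c\in(\max Z,c_H)$. For any $L$, and $\delta$ small depending on $L$, the function $Lf_\delta\circ H$ is admissible for $\{H<c\}$. Its maximum is at least $L|Z|$, which contradicts $c<c_H$ when $L$ is large.
\end{proof}

\subsection{Families of sheaves}

Let $\Bbbk=\mathbb{F}_2$. By a sheaf on a manifold we mean a locally bounded object of the derived category of sheaves of $\Bbbk$-vector spaces. We write $SS(F)$ for the microsupport of $F$ and $\cH^j(F)$ for its cohomology sheaves. Projections are denoted by $\pr$. We use the following facts.
\begin{enumerate}[label=(S\arabic*)]
\item \cite[Proposition 5.4.13]{KS} Suppose that a map $\iota$ is non-characteristic for $F$, that is, no non-zero covector in $SS(F)$ pulls back to zero. Then $SS(\iota^{-1}F)$ lies in the pullback of $SS(F)$. If $\iota$ is an embedding of codimension $d$, then also $\iota^!F\cong\iota^{-1}F[-d]$.
\item \cite[Proposition 5.4.4]{KS} If $\pr:M\times M'\to M$ is proper on the support of $F$, then every $\zeta\in SS(R\pr_*F)$ comes from a covector $(\zeta,0)\in SS(F)$.
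\item \cite[Theorem 1.16]{GS} If $M'$ is a vector space, then without properness every $\zeta\in SS(R\pr_!F)$ is a limit of covectors $\zeta_i$ such that $(\zeta_i,\eta_i)\in SS(F)$ and $|\eta_i|\to0$.
\item \cite[Proposition 5.4.5]{KS} If $M'$ is an interval and all covectors in $SS(F)$ have zero $M'$-component, then $F$ is pulled back from $M$. If $SS(F)$ lies in the zero section, then $F$ is locally constant.
\end{enumerate}

Let $\Omega$ be a convex open subset of a vector space. We view a sheaf $\cF$ on $M\times\Omega$ as a family of sheaves $\cF_z$ on $M$, and write $\sigma$ for the $\Omega$-component of a covector. A vector $v$ is \emph{forward} if $\sigma(v)\leq0$ on $SS(\cF)$. Forward vectors form a convex cone.

\begin{lemma}\label{l:forward}
Let $D\subset\Omega$ be compact and convex, let $z\in D$, and suppose that $z'-z$ is forward for all $z'\in D$. Then the restriction map $R\pr_*(\cF|_{M\times D})\to\cF_z$ is an isomorphism.
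\end{lemma}

\begin{proof}
For a segment starting at $z$ this is a standard consequence of the microlocal cut-off lemma \cite[Proposition 5.2.3]{KS}; see also \cite[Proposition 4.8]{GKS}. In general, the map $D\times[0,1]\to D$ given by $(z',r)\mapsto z+r(z'-z)$ is proper with contractible fibers. Hence we may compute the direct image after pulling back by it. The case of segments allows us to restrict to $D\times\{0\}$, where the family is constant with value $\cF_z$.
\end{proof}

When $z'-z$ is forward, we define the \emph{continuation map} by
\[
\kappa_{z,z'}:\ \cF_z\xleftarrow{\ \sim\ }R\pr_*(\cF|_{M\times[z,z']})\longrightarrow\cF_{z'}.
\]
Applying the lemma to a triangle gives $\kappa_{z',z''}\kappa_{z,z'}=\kappa_{z,z''}$. These maps are natural in $\cF$. By base change and the projection formula, they commute with inverse images, tensor products and direct images with proper support in the $M$ variable.

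Now let $F$ be a sheaf on $M\times\RR$, and let $(t,\tau)$ be the coordinates on $T^*\RR$. We call $F$ \emph{monotone} if $\tau\geq0$ on $SS(F)$. Let $F\langle a\rangle$ be its pullback by $t\mapsto t-a$. The continuation maps of this family are Tamarkin's morphisms
\[
T^a:F\to F\langle a\rangle,\qquad a\geq0 .
\]
They satisfy $T^aT^b=T^{a+b}$ and commute with all morphisms of monotone sheaves. Thus $T$ acts like the Novikov variable, and we omit translations when composing morphisms. The same definition works for sheaves on $M\times(-\infty,m)$.

\begin{lemma}\label{l:window}
Let $F$ be a monotone sheaf on $\RR$, and let $I=(t-w,t]$. Then $T^{2w}$ induces the zero map $H^*_c(I;F)\to H^*_c(I-2w;F)$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:forward} there is a natural exact sequence
\begin{equation}\label{eq:les}
\cdots\to H^{*-1}(F_{t-w})\to H^*_c(I;F)\to H^*(F_t)\xrightarrow{\ T^w\ }H^*(F_{t-w})\to\cdots .
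\end{equation}
Let $x\in H_c^*(I;F)$. By naturality, $T^wx\in H_c^*(I-w;F)$ maps to zero in $H^*(F_{t-w})$. So it comes from some $x'\in H^{*-1}(F_{t-2w})$. Then $T^{2w}x$ is the image of $T^wx'$, which is zero by the sequence for $I-2w$.
\end{proof}

\subsection{Sheaf quantization}

Let $B$ be a covering space of a closed manifold $B_0$. A function $h$ on $T^*B$ is \emph{tame} if it is the lift of a smooth function on $T^*B_0$ that is constant outside a compact set. In coordinates $(q,t;\xi,\tau)$ on $T^*(B\times\RR)$ put
\[
\hat h=\tau\,h(q,\xi/\tau).
\]
This extends continuously by zero to $\tau=0$. It is smooth away from the zero section, and its flow there is complete. On $\{\tau>0\}$ the flow preserves $\tau$, moves $(q,\xi/\tau)$ by $\phi_h^s$, and increases $t$ by the action.

\begin{theorem}[Theorem 3.7, Remark 3.9 and Proposition 3.12 in \cite{GKS}]\label{t:GKS}
Let $V$ be a finite-dimensional space of Poisson commuting tame functions, and let $F$ be a sheaf on $B\times\RR$. There is a family $(\Phi_hF)_{h\in V}$ with $\Phi_0F=F$ whose microsupport lies in
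\[
\{\sigma(e)=-\hat e\ \text{ for all }e\in V\}.
\]
It is unique up to isomorphism, also when $V$ is a line and the family is only given over an interval around $0$. Away from the zero section, its microsupport over $h\in V$ corresponds to the image of $SS(F)$ under the time-one map of $\hat h$. The family is obtained by composing $F$ with a kernel which is unique and does not depend on $F$.
\hfill\qedsymbol
\end{theorem}

By uniqueness of the kernel, $\Phi_e$ takes the family $(\Phi_hF)_h$ to $(\Phi_{e+h}F)_h$. If $F$ is monotone, then all non-negative functions in $V$ are forward. We obtain maps $\kappa_{h,h'}:\Phi_hF\to\Phi_{h'}F$ for $h\leq h'$, and
\begin{equation}\label{eq:translate}
\Phi_e(\kappa_{h,h'})=\kappa_{e+h,\,e+h'} .
\end{equation}
If $V$ contains the constants, then uniqueness also gives $\Phi_{h+a}F=(\Phi_hF)\langle a\rangle$, and $\kappa_{h,h+a}=T^a$ for $a\geq0$.

For $q\in X$ we consider the monotone sheaf
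\[
F_q:=\Bbbk_{\{q\}\times[0,\infty)}
\]
on $X\times\RR$. It represents the fiber $T_q^*X$, and $\kappa_{0,h}:F_q\to\Phi_hF_q$ plays the role of the unit.

\subsection{The kernel and its trace}\label{ss:trace}

Let $h\geq0$ be a smooth function on $T^*N$ with $h=m>0$ on $\{|p|\geq R\}$. Put $Y=(X\times X)/\pi_1(N)$, with points written $(q',q)$. This is a connected covering space of $N\times N$. The preimage of the diagonal of $N\times N$ has one component $N_\alpha$ for each free homotopy class $\alpha$ of loops. The trivial class gives the component $\Delta=\{q'=q\}\cong N$.

Choose a compactly supported $\chi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,2R]$. The function
\[
h^Y(q',p';q,p)=m+\chi(|p|)\,\big(h(q',p')-m\big)
\]
on $T^*Y$ is tame and non-negative. Its flow moves the conormal bundle of $\Delta$ by applying $\phi^s_h$ to the first factor. We define
\[
\cK=(\cK_s)_{s\in\RR},\qquad \cK_s:=\Phi_{sh^Y}\big(\Bbbk_{\Delta\times[0,\infty)}\big).
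\]
This is a sheaf on $Y\times\RR_t\times\RR_s$. By Theorem \ref{t:GKS}, a non-zero covector $(\xi',\xi,\tau,\sigma)\in SS(\cK)$ over $(q',q,t,s)$ is of one of two types.
\begin{enumerate}[label=(\Roman*)]
\item We have $\tau>0$ and $(\xi',\xi,\sigma)=\tau\,(p',-p,-h(q,p))$. Here $(q',p')=\phi^s_h(q,p)$ in $T^*X$, and $t$ is the action of this orbit segment.
\item We have $\tau=\sigma=0$, $q'=q$, $\xi'=-\xi$ and $t\geq sm$.
\end{enumerate}
This description has three consequences.
\begin{enumerate}[label=(K\arabic*)]
\item Away from $\Delta\times\{t\geq sm\}$, every covector in $SS(\cK)$ satisfies $|\xi'|,|\xi|\leq R\tau$. Indeed, orbits with $|p|\geq R$ are constant and have action $sm$.
\item There is a constant $v$ such that $\cK$ vanishes where $d(q',q)>v|s|$, and also where $t<-v|s|$. Indeed, for large $v$ it is locally constant on these sets by (S4), and it vanishes there at $s=0$.
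\item For $q\in X$, the restriction of $\cK$ along $X\to Y$, $q'\mapsto(q',q)$, is the family $(\Phi_{sh}F_q)_s$. This follows from (S1) and uniqueness.
\end{enumerate}

The \emph{trace} of $\cK$ is the sheaf
\[
\cT:=R\pr_*(\cK|_{\Delta\times\RR^2})
\]
on the $(s,t)$-plane. It has continuation maps in the directions of increasing $s$ and decreasing $t$.

\begin{proposition}\label{p:trace}
Suppose that $\min h=0$ and that $h$ has no contractible periodic orbit of period less than $s_*\in(0,\infty]$. On the region $\{0<s<s_*,\ t<sm\}$ the following hold.
\begin{enumerate}
\item The sheaf $\cT$ is locally constant away from the rays $t=sc$, where $c$ is a critical value of $h$. It vanishes for $t<0$.
\item If $s\leq s'$ and $0<t'\leq t$, then the continuation map $\cT_{(s,t)}\to\cT_{(s',t')}$ is non-zero on cohomology.
\end{enumerate}
\end{proposition}

\begin{proof}
In this region the restriction to $\Delta$ is non-characteristic by (K1). By (S1) and (S2), a non-zero covector in $SS(\cT)$ comes from a fixed point of $\phi^s_h$ in $T^*X$. By assumption this is a critical point of $h$, say with value $c$. So the covector is a multiple of $dt-c\,ds$ and lies over the ray $t=sc$. Together with (K2) this proves (1).

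It also shows, by (S4), that $\cT$ is pulled back by the map $(s,t)\mapsto t/s$. Hence the map in (2) depends only on $\theta=t/s$ and $\theta'=t'/s'$, which satisfy $0<\theta'\leq\theta<m$. We may therefore assume that $s=s'$ is as small as we like. For such $s$ we compute $\cK$ from a generating function.

Fix a small $\epsilon>0$. For $d(q',q)<\epsilon$ and $p\in T_q^*N$, let $S_s(q',q,p)$ be the solution of
\[
\partial_sS+h(q',\partial_{q'}S)=0,\qquad S_0=\langle p,\exp_q^{-1}q'\rangle .
\]
For large $|p|$ it equals $S_0-sm$. So it exists for all $(q',q,p)$ on a common interval around $s=0$. Define
\[
\cK':=R\pr_!\,\Bbbk_{\{t+S_s\geq0\}}[n],
\]
where $\pr$ forgets $p$. A closed half-space has no compactly supported cohomology, so $\cK'_0\cong\Bbbk_{\Delta\times[0,\infty)}$.

We estimate $SS(\cK')$ by applying (S3) in a local trivialization of $T^*N$. A non-zero covector is a limit of covectors $\tau_i(dt+dS)$, with their $p$-components removed, taken at points $p_i$ with $\tau_i\partial_pS\to0$. After passing to a subsequence there are two cases.
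\begin{itemize}
\item The $p_i$ converge to some $p$. Then $\tau>0$ and $\partial_pS=0$ in the limit. The derivatives $\partial_pS$ and $\partial_qS$ are constant along characteristics. Hence the characteristic through the limit point starts at $(q,p)$, and the covector is of type (I).
\item We have $|p_i|\to\infty$. Then $|\partial_{q'}S|\to\infty$, so $\tau_i\to0$. Since $\partial_sS=-m$, the limit has $\tau=\sigma=0$.
\end{itemize}
In both cases $\sigma=-\widehat{h^Y}$. For small $s$ the first case does not occur where $d(q',q)>\epsilon/2$. By (S4), $\cK'$ vanishes there, and we extend it by zero to $Y$. Uniqueness in Theorem \ref{t:GKS} now gives $\cK'\cong\cK$ for small $s$.

For small $s>0$ put $h_s(q,p)=-S_s(q,q,p)/s$. We have shown that
\[
\cT_{(s,s\theta)}=R\Gamma_c\big(\{h_s\leq\theta\};\Bbbk\big)[n],
\]
and the continuation maps in $t$ are the restriction maps. The functions $h_s$ equal $m$ outside a compact set and converge uniformly to $h$ as $s\to0$. So for small $s$ the sets $\{h_s\leq\theta'\}\subset\{h_s\leq\theta\}$ are compact and non-empty. The restriction map between them is non-zero on $H^0$.
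\end{proof}

\section{Proof of results}

\subsection{An algebraic lemma}

The next lemma is our form of the argument in \cite[Section 3.1]{MSV}. Its hypothesis says that each $u_j$ agrees, up to $T^b$-torsion, with a morphism of valuation $a$. Under composition the gain $a$ accumulates, while the loss $b$ occurs only once.

\begin{lemma}\label{l:algebraic}
Let $u_j:G_j\to G_{j+1}$, $j\geq0$, be morphisms of monotone sheaves, and let $a>0$ and $b\geq0$. Suppose that there are morphisms $y_j:G_j\langle a\rangle\to G_{j+1}$ with $T^bu_j=T^{b+a}y_j$. Then for all $k\geq1$,
\[
T^b\,u_{k-1}\cdots u_0=T^{b+ka}\,y_{k-1}\cdots y_0 .
\]
\end{lemma}

\begin{proof}
The case $k=1$ is the hypothesis. Suppose the formula holds for $k$. Since $T$ commutes with all morphisms,
\[
T^bu_k\,u_{k-1}\cdots u_0=T^{ka}\,(T^bu_k)\,y_{k-1}\cdots y_0=T^{b+(k+1)a}\,y_k\cdots y_0 .\qedhere
\]
\end{proof}

\subsection{Finiteness of the capacity}

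In this subsection $h,m,R,\rho$ are as in Theorem \ref{t:hole}. Put $b=2R\rho$ and fix $a>0$ with $b+a<m$. We first show that a missed point gives the unit of the fiber positive valuation. The first step is an interleaving estimate of the kind introduced in \cite{AI}.

\begin{proposition}\label{p:valuation}
For every $q\in X$ there is a morphism $y:F_q\langle a\rangle\to\Phi_hF_q$ such that $T^b\kappa_{0,h}=T^{b+a}y$.
\end{proposition}

\begin{proof}
Write $G=\Phi_hF_q$, and let $q'$ be as in Theorem \ref{t:hole}. Note that $q'\neq q$. The microsupport of $G$ has no non-zero covector over $\{q'\}\times\RR$, and $G$ vanishes for $t\ll0$ by (K2) and (K3). Hence
\begin{equation}\label{eq:hole}
G|_{\{q'\}\times\RR}=0 .
\end{equation}
Moreover, over $X\times(-\infty,m)$ the microsupport of $G$ satisfies $|\xi|\leq R\tau$, as in (K1).

Let $\ell:\RR\to X$ be a unit speed geodesic with $\ell(0)=q$ and $\ell(r_0)=q'$, where $0<r_0\leq\rho$. Put $J=(-\infty,b+a)$, and pull $G$ back by the map
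\[
(t,r,e)\mapsto(\ell(r),t-e),\qquad t\in J,\quad r\in\RR,\quad e>b+a-m .
\]
Its image lies in $X\times(-\infty,m)$, so it is non-characteristic. We obtain a family of sheaves on $J$ with parameters $(r,e)$. By (S1), a vector $(v_r,v_e)$ is forward whenever $v_e\geq R|v_r|$. So the continuation map from $(0,0)$ to $(0,b)$ factors through the sheaf at $(r_0,b/2)$, which is zero by \eqref{eq:hole}.

In other words, $T^b$ vanishes on $i^{-1}G$, where $i:\{q\}\times J\to X\times J$ is the inclusion. By (S1) it also vanishes on $i^!G\cong i^{-1}G[-n]$. Over $X\times J$ the morphism $\kappa_{0,h}$ factors through $i_*i^!G$, because $F_q$ is supported on $\{q\}\times\RR$. Therefore $T^b\kappa_{0,h}$ restricts to zero on $X\times J$. Equivalently, its composition with the first map in the exact sequence
\[
0\to\Bbbk_{\{q\}\times[0,b+a)}\to F_q\xrightarrow{\ T^{b+a}\ }F_q\langle b+a\rangle\to0
\]
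is zero. So it factors through the second map, as claimed.
\end{proof}

Next we take powers and pass from the fibers to the trace. The passage uses only that $N$ has dimension $n$. A related device appears in Viterbo's inverse reduction inequalities \cite{Vit22}.

\begin{proof}[Proof of Theorem \ref{t:hole}]
Let $U$ be the interior of $h^{-1}(0)$. Set
\[
\mu=\max h,\qquad w=(n+1)b+2,
\]
and choose an integer $k$ with $ka\geq2w$. We will prove that
\[
\cHZ(U)\leq w+(n+1)k\mu .
\]
Suppose instead that $g$ is admissible for $U$ and $m(g)>w+(n+1)k\mu$. Define
\[
s_i=\frac{w+ik\mu}{m(g)}\in(0,1),\qquad i=0,\dots,n+1 .
\]
At every point $dg=0$ or $dh=0$, so $g$ and $h$ Poisson commute. Since $g\geq0$, and $g=m(g)$ wherever $h>0$, we have
\begin{equation}\label{eq:order}
s_ig+kh\leq s_{i+1}g .
\end{equation}

Fix $q\in X$ and $i\leq n$. Apply Theorem \ref{t:GKS} to $F_q$ and the span of $g$, $h$ and $1$. Let
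\[
G_j=\Phi_{s_ig+jh}F_q,
\]
and let $u_j:G_j\to G_{j+1}$ be the continuation map. Proposition \ref{p:valuation} can be written as $\kappa_{0,h+b}=y\circ\kappa_{0,b+a}$. Applying $\Phi_{s_ig+jh}$ to this and using \eqref{eq:translate} gives $T^bu_j=T^{b+a}y_j$ for some $y_j$. By Lemma \ref{l:algebraic} and \eqref{eq:order},
\begin{equation}\label{eq:divisible}
T^b\kappa_{s_ig,\,s_{i+1}g}\ \text{ factors through }\ T^{2w}:\Phi_{s_ig}F_q\to(\Phi_{s_ig}F_q)\langle2w\rangle .
\end{equation}

Now let $\cK$ and $\cT$ be the kernel and the trace of $g$, and put $I=(-1,w-1]$. Consider the bounded complexes on $N$ given by
\[
\cW_i:=R\pr_!\big(\cK_{s_i}\langle ib\rangle|_{\Delta\times I}\big).
\]
The continuation map in $s$, followed by $T^b$, gives a morphism $\cW_i\to\cW_{i+1}$. By (K3), its stalk at a point with lift $q$ is obtained by applying $R\Gamma_c(\{q\}\times I;\,\cdot\,)$ to a translate of $T^b\kappa_{s_ig,s_{i+1}g}$. By \eqref{eq:divisible} and Lemma \ref{l:window}, it is zero on cohomology. So $\cW_i\to\cW_{i+1}$ vanishes on all cohomology sheaves.

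Such a morphism raises by one the filtration on hypercohomology that comes from the spectral sequence $H^l(N;\cH^j(\cW_i))\Rightarrow H^{l+j}(N;\cW_i)$. Only the columns $0\leq l\leq n$ can be non-zero. Hence the composition
\begin{equation}\label{eq:zero}
H^*(N;\cW_0)\to H^*(N;\cW_{n+1})
\end{equation}
is zero.

On the other hand, $H^*(N;\cW_i)=H^*_c(I-ib;\cT_{s_i})$. The lower endpoint of $I-ib$ is negative, and $\cT$ vanishes there by Proposition \ref{p:trace}(1). So \eqref{eq:les} identifies \eqref{eq:zero} with the continuation map
\[
H^*(\cT_{(s_0,\,w-1)})\to H^*(\cT_{(s_{n+1},\,1)}).
\]
Since $w-1<s_0\,m(g)$ and $s_{n+1}<1$, this map is non-zero by Proposition \ref{p:trace}(2). This is a contradiction.
\end{proof}

\subsection{Entropy and almost existence}

The volume entropy of $N$ is
\[
h_{vol}=\lim_{\rho\to\infty}\frac1\rho\log\vol B(q,\rho),
\]
where $B(q,\rho)$ is the open ball in $X$. The limit exists uniformly in $q$. It is positive exactly when $\pi_1(N)$ has exponential growth. We write $h_{top}(A)$ for the topological entropy of $\phi_H$ on a compact invariant set $A$.

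\begin{theorem}\label{t:entropy}
Let $H$ be an exhausting function on $T^*N$, and let $Z\subset(c_H,\infty)$ be compact. Suppose that $|p|<R$ on $\{H\leq\max Z\}$. Then
\[
h_{top}\big(H^{-1}(Z)\big)\geq\frac{|Z|}{2R}\,h_{vol}.
\]
\end{theorem}

\begin{proof}
We may assume $|Z|>0$. Fix $0<\theta<|Z|/(2R)$ and $L>0$. We claim that there is $q\in X$ with the following property: every $q'\in B(q,\theta L)\setminus\{q\}$ is reached from $T_q^*X$ by an orbit of $H$, with energy in $Z$, in time at most $L$.

To see this, take $h=Lf_\delta\circ H$ with $f_\delta$ as in \eqref{eq:f}. For small $\delta$ it equals a constant $m\geq L|Z|$ on $\{|p|\geq R\}$. It also vanishes on $\{H<c\}$ for some $c>c_H$, and this set has infinite capacity. Thus the hypothesis of Theorem \ref{t:hole} must fail for $\rho=\theta L$. That is, there is $q_\delta\in X$ such that the projection of $\phi^1_h(T^*_{q_\delta}X)$ contains $B(q_\delta,\theta L)$.

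A non-constant orbit of $h$ over the time interval $[0,1]$ is an orbit segment of $H$. Its duration is at most $L$ and its energy is within $\delta$ of $Z$. After applying deck transformations, $q_\delta$ converges to a point $q$ along a sequence $\delta\to0$. The claim follows by compactness.

The rest is the covering argument of Manning \cite{Man}. Give $T^*N$ a metric for which the projection to $N$ does not increase distances. Let $\epsilon>0$ be less than the injectivity radius of $N$. Let $r(L)$ be the least number of sets needed to cover $H^{-1}(Z)$, where the orbits of any two points of one set must stay within distance $\epsilon$ during $[0,L]$.

Suppose that two points of one such set lie over the image of $q$ in $N$. Lift their orbits to start in $T_q^*X$. Then the projections to $X$ also stay within distance $\epsilon$. By the claim, $B(q,\theta L)\setminus\{q\}$ is therefore covered by the $\epsilon$-neighborhoods of at most $r(L)$ paths. Each path has length at most $L\max_{H^{-1}(Z)}|\partial_pH|$. So
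\[
\vol B(q,\theta L)\leq C\,(1+L)\,r(L),
\]
with $C$ independent of $L$. Letting $L\to\infty$ gives $\theta\,h_{vol}\leq h_{top}(H^{-1}(Z))$. Finally let $\theta$ tend to $|Z|/(2R)$.
\end{proof}

\begin{corollary}\label{co:entropy}
If $\pi_1(N)$ has exponential growth, then $h_{top}(H^{-1}(c))>0$ for almost every $c>c_H$.
\end{corollary}

\begin{proof}
For fixed $L$ and $\epsilon$, consider the largest number of points of $H^{-1}(c)$ whose orbits pairwise reach distance at least $\epsilon$ during $[0,L]$. This number is upper semi-continuous in $c$. Hence $c\mapsto h_{top}(H^{-1}(c))$ is a Borel function. If the corollary fails, then this function vanishes on a compact set $Z\subset(c_H,\infty)$ with $|Z|>0$. Every ergodic measure is supported on a single level, so the variational principle gives $h_{top}(H^{-1}(Z))=0$. This contradicts Theorem \ref{t:entropy}.
\end{proof}

To turn entropy into periodic orbits we use the flow version of Katok's theorem.

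\begin{theorem}[\cite{Kat}, see \cite{LS} for flows]\label{t:Katok}
A smooth flow without rest points on a closed three-manifold has infinitely many geometrically distinct periodic orbits if its topological entropy is positive.
\hfill\qedsymbol
\end{theorem}

\begin{corollary}\label{co:surface}
Almost existence holds on the cotangent bundle of every closed surface.
\end{corollary}

\begin{proof}
If $\chi(N)<0$, then $\pi_1(N)$ has exponential growth. Levels below $c_H$ are handled by Lemma \ref{l:below}. Almost every level above $c_H$ is regular and has positive entropy by Corollary \ref{co:entropy}. By Theorem \ref{t:Katok}, such a level carries infinitely many periodic orbits.

The remaining cases were known. After passing to a double cover if necessary, $N$ is $S^2$ or $T^2$. Its disk bundles have finite Hofer-Zehnder capacity by \cite{AFO} and \cite{Irie} respectively, so Theorem \ref{t:HZ} applies.
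\end{proof}

\subsection{Restricted contact type}

For these hypersurfaces the actions of the relevant chords are bounded above. We show that this makes the limit of $\cK_s$ as $s\to\infty$ locally constant on $Y$, for large fixed $t$. Its non-vanishing over $\Delta$ then passes to every $N_\alpha$. A comparable rigidity, for wrapped Fukaya categories of Weinstein subdomains of simply connected cotangent bundles, was found by Lazarev and Sylvan \cite{LSy}.

\begin{theorem}\label{t:restricted}
Let $\Sigma\subset T^*N$ be a closed hypersurface of restricted contact type. If no closed characteristic of $\Sigma$ is contractible in $T^*N$, then every non-trivial free homotopy class $\alpha$ contains a closed characteristic of $\Sigma$.
\end{theorem}

\begin{proof}
We may assume that $\Sigma$ is connected. Since $n\geq2$, we have $H_{2n-1}(T^*N;\Bbbk)=0$, so $\Sigma$ bounds a compact domain $K$. After a fiberwise translation by a closed one-form on $N$, the given primitive has the form $\lambda+du$. Its Liouville field $\nu$ is transverse to $\Sigma$, and it points out of $K$ because it expands volume. Choose a collar $\Sigma\times[1,1+\delta]$ on which $\nu=r\partial_r$.

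Let $h$ equal $0$ on $K$, $f(r)$ on the collar, and $1$ elsewhere. We take $f$ such that $h$ is smooth, $f'>0$ on $(1,1+\delta)$, and $f$ is convex on $[1,1+\delta/2]$. The critical values of $h$ are $0$ and $1$. Its periodic orbits correspond to closed characteristics of $\Sigma$, in the same free homotopy classes. Let $\cK$ and $\cT$ be its kernel and trace.

An orbit segment of duration $s$ from $x$ to $x'$ has action
\[
s\big(h(x)-dh_x(\nu)\big)+u(x')-u(x).
\]
Fix $t_0>0$ larger than the oscillation of $u$ on the union of $K$ and the collar. By convexity, $h-dh(\nu)\leq0$ wherever $h\leq h_0:=f(1+\delta/2)$. So an orbit segment with $s>0$ and action $t_0$ has energy greater than $h_0$. Define
\[
\cE:=\cK|_{\{t=t_0,\ s>t_0\}},
\]
a family of sheaves $\cE_s$ on $Y$. Each $\cE_s$ has compact support by (K2), and so is bounded. By (K1) and (S1), the covectors in $SS(\cE)$ satisfy
\begin{equation}\label{eq:cone}
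|\xi'|,|\xi|\leq-\frac{R}{h_0}\,\sigma .
\end{equation}
Using the continuation maps in $s$, we set $\cP^j=\varinjlim_s\cH^j(\cE_s)$.

We first show that each $\cP^j$ is locally constant. Let $B$ be a closed ball in a chart of $Y$, and let $y\in B$. By \eqref{eq:cone}, for a large constant $L$ all vectors from $(y,s)$ to $B\times\{s+L\}$ are forward. Let $D$ be the convex hull of this point and this ball. Lemma \ref{l:forward} gives a map
\[
H^j(\cE_{(y,s)})\cong H^j(D;\cE)\to H^j(B;\cE_{s+L}).
\]
We have $\{y\}\times[s,s+L]\subset D\subset B\times[s,s+L]$. So composing this map with restriction from $B$ to $y$, in either order, gives a continuation map. Thus $\varinjlim_sH^j(B;\cE_s)\to\cP^j_y$ is an isomorphism for every $y\in B$, and $\cP^j$ is constant on the interior of $B$.

Next we show that some $\cP^j$ is non-zero. By Proposition \ref{p:trace} with $s_*=\infty$, the groups $H^*(\Delta;\cE_s)=H^*(\cT_{(s,t_0)})$ are non-zero, and the continuation maps between them are isomorphisms. Their hypercohomology spectral sequences have $n+1$ columns, and cohomology on the compact space $\Delta$ commutes with direct limits. Hence $\cP^j|_\Delta\neq0$ for some $j$. Since $Y$ is connected,
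\begin{equation}\label{eq:nonzero}
\cP^j|_{N_\alpha}\neq0 .
\end{equation}

Suppose now that $h$ has no periodic orbit in the class $\alpha$. Let $\cV$ be a local system on $N_\alpha$, of any rank. Consider the sheaf
\[
\mathcal{Q}:=R\pr_*\,R\mathcal{H}om\big(\cK|_{N_\alpha\times\RR^2},\ \cV\boxtimes\Bbbk_{\RR^2}\big)
\]
on the $(s,t)$-plane. The restriction to $N_\alpha$ is non-characteristic by (K1), and $\pr$ is proper on the support by (K2). Applying $R\mathcal{H}om(\,\cdot\,,\cV\boxtimes\Bbbk_{\RR^2})$ sends the microsupport into its negative \cite[Proposition 5.4.14]{KS}. By (S1) and (S2), a non-zero covector in $SS(\mathcal{Q})$ with $s>0$ would give an $s$-periodic orbit in the class $\alpha$. So $\mathcal{Q}$ is locally constant on $\{s>0\}$. It vanishes for small $s$ by (K2), and hence for all $s>0$. Taking the costalk at $(s,t_0)$ gives
\begin{equation}\label{eq:orth}
R\mathrm{Hom}(\cE_s|_{N_\alpha},\cV)=0 .
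\end{equation}
By induction on the length, \eqref{eq:orth} also holds when $\cV$ is a bounded complex with locally constant cohomology.

Let $P$ be the homotopy colimit of the $\cE_s|_{N_\alpha}$ over integers $s>t_0$, taken in the unbounded derived category. Its cohomology sheaves are the restrictions to $N_\alpha$ of the locally constant sheaves above. Fix $s$, and choose $d\geq j$ such that $\cE_s$ has no cohomology above degree $d$. The map $\cE_s|_{N_\alpha}\to P$ factors through the truncation $P^{\leq d}$. Its composition with the map from $P^{\leq d}$ to the truncation $P^{[j,d]}$ is zero by \eqref{eq:orth}. Therefore $\cH^j(\cE_s)|_{N_\alpha}\to\cP^j|_{N_\alpha}$ is zero for every $s$. This contradicts \eqref{eq:nonzero}.
\end{proof}

\end{document}
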